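# Berger's theorem for conformal holonomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the holonomy algebra of every smooth conformal manifold of dimension at least three is spanned by Ricci-flat algebraic curvature tensors. We then classify, in all dimensions and signatures, the conformal holonomy algebras that act irreducibly or, more generally, completely reducibly. Every algebra on the list is realised. The only proper conformal holonomy algebras that stay irreducible after complexification are those of generic 2- and 3-distributions in dimensions five and six.

## 1. Introduction

Let $(M,c)$ be a connected smooth conformal manifold of signature $(p,q)$, with $n=p+q\ge3$. Its *conformal holonomy algebra* $\mathfrak{hol}(M,c)\subset\mathfrak{so}(p+1,q+1)$ is the holonomy algebra of the normal tractor connection. Nurowski [Nu] and Bryant [Br2] attached conformal structures to generic distributions in dimensions 5 and 6. Hammerl and Sagerschnig [HS] characterised these structures by holonomy in $G_{2(2)}$ and $\mathrm{Spin}(3,4)$, or equivalently by a generic twistor spinor. To ask which other such geometries exist is to ask for a conformal analogue of Berger's list. This problem is raised in [Alt, ADL, Li].

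### Previous results

- Armstrong [Ar1] treated Riemannian signature. The irreducible Lorentzian case was settled in [DL, ADL].
- A unitary conformal holonomy algebra is special unitary [Lt, CG2].
- Alt [Alt] listed the irreducible candidates that act transitively on the Möbius sphere. His list includes $\mathrm{Sp}(1)\mathrm{Sp}(r,s)$ and $\mathrm{Spin}(1,8)$.
- Leistner [Le] proved Berger's criterion for conformal classes containing a metric with vanishing Cotton tensor.
- Čap, Gover, Graham and Hammerl [CGGH], following Graham and Willse [GW], identified infinitesimal conformal and ambient holonomy, up to the order to which the ambient metric is defined. Hence Berger's list applies when $n$ is odd and $c$ is real-analytic.
- Armstrong [Ar2] classified irreducible projective holonomy, and with it the irreducible holonomies of Ricci-flat cones.

Both [ADL] and [Li] name the lack of a general Berger criterion as the obstacle to a classification.

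### Results

Let $V$ be a real or complex vector space with a nondegenerate symmetric bilinear form, and let $\mathfrak a\subset\mathfrak{so}(V)$ be a subspace. Let $K(\mathfrak a)$ be the space of maps $R:\Lambda^2V\to\mathfrak a$ satisfying the first Bianchi identity. Let $K_0(\mathfrak a)$ be the subspace with zero Ricci contraction, and put
$$L(\mathfrak a)=\operatorname{span}\{R(u,w):R\in K_0(\mathfrak a),\ u,w\in V\}.$$
These constructions commute with complexification. We write $\mathfrak a_v$ for the annihilator in $\mathfrak a$ of a vector $v$.

**Theorem A.** *Every conformal holonomy algebra $\mathfrak h$, in every dimension $n\ge3$, satisfies $\mathfrak h=L(\mathfrak h)$. In particular it is a Berger algebra.*

**Theorem B.** *The irreducibly acting conformal holonomy algebras are exactly the following.*

| algebra | representation | conditions |
|---|---|---|
| $\mathfrak{so}(p+1,q+1)$ | $\mathbb R^{p+1,q+1}$ | $p+q\ge3$ |
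| $\mathfrak{su}(r,s)$ | $\mathbb R^{2r,2s}$ | $r,s\ge1,\ r+s\ge3$ |
| $\mathfrak{sp}(r,s)$ | $\mathbb R^{4r,4s}$ | $r,s\ge1$ |
| $\mathfrak g_{2(2)}$ | $\mathbb R^{3,4}$ or $\mathbb R^{4,3}$ | |
| $\mathfrak{spin}(3,4)$ | $\mathbb R^{4,4}$ | |
| $\mathfrak{so}(m,\mathbb C)$ | $\mathbb R^{m,m}$ | $m\ge5$ |
| $\mathfrak g_2^{\mathbb C}$ | $\mathbb R^{7,7}$ | |
| $\mathfrak{spin}(7,\mathbb C)$ | $\mathbb R^{8,8}$ | |

Theorem B is the irreducible case of a more general classification. In the next table $r,s\ge0$ and $r+s=m$.

| complex orthogonal representation | real forms |
|---|---|
| $\mathfrak{so}(m,\mathbb C)$ on $\mathbb C^m$, $m\ge5$ | $\mathfrak{so}(r,s)$ on $\mathbb R^{r,s}$ |
| $\mathfrak{sl}(m,\mathbb C)$ on $\mathbb C^m\oplus\mathbb C^{m*}$, $m\ge3$ | $\mathfrak{su}(r,s)$ on $\mathbb R^{2r,2s}$; $\mathfrak{sl}(m,\mathbb R)$ on $\mathbb R^m\oplus\mathbb R^{m*}$ |
| $\mathfrak{sp}(2m,\mathbb C)$ on $\mathbb C^{2m}\otimes\mathbb C^2$, $m\ge2$ | $\mathfrak{sp}(r,s)$ on $\mathbb R^{4r,4s}$; $\mathfrak{sp}(2m,\mathbb R)$ on $\mathbb R^{2m}\otimes\mathbb R^2$ |
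| $\mathfrak g_2^{\mathbb C}$ on $\mathbb C^7$ | $\mathfrak g_2$ on $\mathbb R^7$; $\mathfrak g_{2(2)}$ on $\mathbb R^{3,4}$ |
| $\mathfrak{spin}(7,\mathbb C)$ on $\mathbb C^8$ | $\mathfrak{spin}(7)$ on $\mathbb R^8$; $\mathfrak{spin}(3,4)$ on $\mathbb R^{4,4}$ |

A *real block* is an entry on the right, with either sign of the metric. A *complex block* is an entry on the left, regarded as a real representation with the real part of its bilinear form.

**Theorem C.** *Let $V=\mathbb R^{p+1,q+1}$ with $p+q\ge3$, and let $\mathfrak h\subset\mathfrak{so}(V)$ be a subalgebra acting completely reducibly. Then $\mathfrak h$ is a conformal holonomy algebra if and only if*
$$V=V_0\perp V_1\perp\dots\perp V_k,\qquad \mathfrak h=\mathfrak h_1\oplus\dots\oplus\mathfrak h_k,\qquad k\ge0,$$
*where $\mathfrak h_i$ acts only on $V_i$ and each $(\mathfrak h_i,V_i)$ is a block. Each such algebra is realised by a real-analytic conformal structure.*

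The last three entries of Theorem B have the following geometry.

**Theorem D.** *Suppose the tractor bundle has a parallel symmetric endomorphism $J$ with $J^2=-1$, and put $d=n/2$. Then locally on a dense open set $c=[\operatorname{Im}\gamma]$, where $\gamma$ is a holomorphic metric with $\operatorname{Ric}^\gamma=(d-1)\gamma$. Conversely, for every such $\gamma$ the conformal holonomy of $\operatorname{Im}\gamma$ is the holonomy of the holomorphic cone $dz^2+z^2\gamma$.*

For $n\neq4$, the proof of Theorem A uses the $W$-tractor of [GP]. That this tensor takes values in the holonomy algebra was observed in [CGGH]. We apply the observation pointwise, so neither an ambient metric nor analyticity is needed. For $n=4$ the $W$-tractor loses the Weyl curvature, and we give a different argument.

We do not classify the algebras that fail to act completely reducibly. They satisfy Theorem A and preserve a nonzero totally null subspace. The corresponding local geometry is described in [Li].

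## 2. The Berger criterion

Passing to the universal cover does not change the holonomy algebra. In Sections 2 and 3 we therefore assume that $M$ is simply connected.

Identify $\Lambda^2V$ with $\mathfrak{so}(V)$ by $(a\wedge b)z=\langle b,z\rangle a-\langle a,z\rangle b$. By pair symmetry, $K(\mathfrak a)\subset S^2\mathfrak a$.

### 2.1 Tractors

Let $g\in c$ have Levi-Civita connection $D$ and Schouten tensor $P$. It splits the tractor bundle as $\mathcal T=\mathbb RX\oplus TM\oplus\mathbb RY$. Here $X,Y$ are null and orthogonal to $TM$, and $\langle X,Y\rangle=1$. The normal connection is [BEG]
$$\nabla_uX=u,\qquad \nabla_uw=D_uw-P(u,w)X-g(u,w)Y,\qquad \nabla_uY=P(u).\tag{1}$$
Let $W$ be the Weyl tensor and $C_{abc}=D_aP_{bc}-D_bP_{ac}$ the Cotton tensor. In a frame $E_a$ of $TM$, the curvature of $\nabla$ is
$$\Omega_{ab}=\tfrac12W_{ab}{}^{cd}E_c\wedge E_d+C_{ab}{}^cE_c\wedge X.\tag{2}$$
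The tensor $C$ is trace-free, $C_{[abc]}=0$, and $D^cW_{abcd}=(n-3)C_{abd}$. The Bach tensor $B_{bc}=D^aC_{abc}-P^{ad}W_{abcd}$ is symmetric and trace-free.

The holonomy algebras $\mathfrak h_x$ form a parallel subbundle of $\mathfrak{so}(\mathcal T)$. By the Ambrose–Singer theorem, it is the smallest parallel subbundle containing the values of $\Omega$.

The next lemma is an elementary form of the comparison principle of [CGH].

**Lemma 1.** *Trivialise $\mathcal T$ near a point $o$ by radial parallel transport. Then $x\mapsto\mathbb RX(x)$ is a local diffeomorphism at $o$ to the quadric of null lines in $\mathcal T_o$. Consequently, if $S$ is a parallel, symmetric, non-scalar endomorphism of $\mathcal T\otimes\mathbb C$, then $\langle SX,X\rangle\ne0$ on a dense open set.*

*Proof.* The differential at $o$ is the isomorphism $\nabla X:T_oM\to X^\perp/\mathbb RX$.

The endomorphism $S$ is constant in this trivialisation. If $\langle SX,X\rangle$ vanished near $o$, the quadratic form of $S$ would vanish on an open piece of the real null cone. That piece is Zariski dense in the irreducible complex null cone, so $S$ would be scalar. ∎

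**Proposition 2.** *For all $x$ in a dense open subset of $M$, the curvature $\Omega_x$ takes values in $L((\mathfrak h_x)_X)$.*

This implies Theorem A. The spaces $L(\mathfrak h_x)\subset\mathfrak h_x$ form a parallel subbundle. It contains the curvature on a dense set, hence everywhere, and so it equals the holonomy bundle.

### 2.2 Proof of Proposition 2 for $n\ne4$

Differentiate (2), coupling $\nabla$ with $D$. This gives
$$\nabla^a\Omega_{ab}=\tfrac{n-4}2\,C^{cd}{}_b\,E_c\wedge E_d+B_b{}^cE_c\wedge X.\tag{3}$$
In the first coefficient, the divergence of $W$ contributes $(n-3)/2$. The derivative of $X$ contributes $-1/2$, because $C_{[abc]}=0$.

Define $R:\Lambda^2\mathcal T\to\mathfrak{so}(\mathcal T)$ by
$$R(X,\cdot)=0,\qquad R(E_a,E_b)=\Omega_{ab},\qquad R(E_b,Y)=\tfrac1{n-4}\nabla^a\Omega_{ab}.$$
Its values lie in $\mathfrak h_x$, since the holonomy bundle is parallel, and they annihilate $X$. Up to skew symmetry in each pair, the only components of $\langle R(u,w)z,y\rangle$, listed in the order $u,w,y,z$, are
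$$R_{abcd}=W_{abcd},\qquad R_{abcY}=R_{cYab}=C_{abc},\qquad R_{bYcY}=\tfrac1{n-4}B_{bc}.$$
So $R$ has pair symmetry and zero total alternation, and therefore satisfies the Bianchi identity. Since $X$ inserts trivially, the Ricci contraction of $R$ consists of traces of $W$, $C$ and $B$, which vanish. Thus $R\in K_0((\mathfrak h_x)_X)$, and its image contains that of $\Omega_x$. ∎

### 2.3 Proof of Proposition 2 for $n=4$

We complexify all fibres. Call $\beta=a\wedge b$ a *null bivector* if $a,b$ span a totally null plane. Then $\beta\wedge\beta=0$ and $\beta^2=0$, so $\beta\otimes\beta$ is a Ricci-flat curvature tensor. Applying any $Z\in\mathfrak{so}(V)$ shows that $[Z,\beta]\otimes\beta+\beta\otimes[Z,\beta]$ is one too. Hence:

$(*)$ *If $\beta\in\mathfrak a$ is a null bivector, then $L(\mathfrak a)$ contains $\beta$ and every element of $\mathfrak a$ of the form $[Z,\beta]$ with $Z\in\mathfrak{so}(V)$.*

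Work locally. Put $U=T_xM\otimes\mathbb C$ and split $\Lambda^2U=\Lambda^+\oplus\Lambda^-$. The two summands are treated in the same way, so consider $\Lambda^+\cong\mathfrak{sl}(2,\mathbb C)$. It acts on $U$ as two copies of $\mathbb C^2$. For a standard triple $(e,h,f)$ we thus have $h^2=1$ and $he=e$ on $U$. The eigenspaces of $h$ are totally null, and $e,f$ are null bivectors.

For $\alpha\in\Lambda^+$, formula (2) reads
$$\Omega(\alpha)=W^+(\alpha)+C(\alpha)\wedge X,\qquad C(\alpha)=-(D^cW^+)(\alpha)E_c .\tag{4}$$
Here $W^+$ is a symmetric trace-free endomorphism of $\Lambda^+$. Each $D^cW^+$ has zero Ricci contraction, so for dual bases $\alpha_i,\alpha^i$ of $\Lambda^+$ we have
$$\sum_i\alpha^i\,C(\alpha_i)=0.\tag{5}$$

Let $\mathfrak b=(\mathfrak h_x\otimes\mathbb C)\cap(\Lambda^+\oplus U\wedge X)$. This Lie algebra annihilates $X$ and contains $\Omega(\Lambda^+)$. We show that $\Omega(\Lambda^+)\subset L(\mathfrak b)$ in three cases, which together cover a dense open set.

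*Case 1: $W^+=0$ near $x$.* Then $\Omega(\Lambda^+)=0$ by (4).

*Case 2: the image of $W^+_x$ contains a non-nilpotent element.* Then $\mathfrak b$ contains an element $h+v\wedge X$, with $h$ part of a standard triple. Conjugating by $\exp(hv\wedge X)$, we may assume $h\in\mathfrak b$. This changes neither the projection of $\mathfrak b$ to $\Lambda^+$ nor the truth of the statement $\mathfrak b=L(\mathfrak b)$, which we now prove.

The algebra $\mathfrak b$ is the sum of its $\operatorname{ad}h$-eigenspaces. Eigenvectors with eigenvalue $\pm2$ are multiples of $e$ or $f$. Those with eigenvalue $\pm1$ have the form $y\wedge X$ with $y$ null. All of these are null bivectors, so they lie in $L(\mathfrak b)$.

The zero eigenspace is $\mathbb Ch$. Since $W^+$ is symmetric, nonzero and trace-free, its image is not $\mathbb Ch$. Hence $\mathfrak b$ contains $e$ or $f$, and $h=[e,f]\in L(\mathfrak b)$ by $(*)$.

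*Case 3: near $x$, $W^+$ is nonzero and its image consists of nilpotent elements.* The image is then a line. So $W^+=e\otimes e$ for a smooth local section $e$ with $\langle e,e\rangle=0$. It follows that $(D_cW^+)(e)=0$, and so $C(e)=0$.

Complete $e$ to a standard triple at $x$, and put $v=C(f)$ and $w=ev$. Equation (5) becomes $\frac12hC(h)+ev=0$, so $C(h)=-2w$. Thus, for some $\lambda\ne0$,
$$\Omega(e)=0,\qquad\Omega(h)=-2\,w\wedge X,\qquad\Omega(f)=\lambda e+v\wedge X.$$
Let $\Pi=\ker e=\operatorname{im}e$. This is a totally null plane, and $e\in\Lambda^2\Pi$.

If $w=0$, then $\Omega(f)$ lies in $\Lambda^2(\Pi\oplus\mathbb CX)$ and is a null bivector, so $(*)$ applies.

If $w\neq0$, then $\beta=w\wedge X$ is a null bivector in $\mathfrak b$. Write $\lambda e=w\wedge u$ with $u\in\Pi$. Both $u$ and $v$ are orthogonal to $w$ and $X$. Hence there is a skew endomorphism $Z$ with $Zw=v$ and $ZX=u$. Then $\Omega(f)=[Z,\beta]$, and $(*)$ finishes the proof. ∎

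## 3. Necessity in Theorem C

We use three classical facts. Let $G$ be a compact connected group acting irreducibly on a Euclidean space, with Lie algebra $\mathfrak k$.

1. If $G$ is not transitive on the unit sphere, every $R\in K(\mathfrak k)$ is $G$-invariant (Simons [Si]). Such an $R$ is the curvature of a Riemannian symmetric space, so it vanishes if it is Ricci-flat.
2. If $G$ is transitive and semisimple, then $\mathfrak k$ is one of $\mathfrak{so}(m)$, $\mathfrak{su}(m)$, $\mathfrak{sp}(m)$, $\mathfrak{sp}(m)\oplus\mathfrak{sp}(1)$, $\mathfrak g_2$, $\mathfrak{spin}(7)$, $\mathfrak{spin}(9)$, in its usual representation (Montgomery–Samelson and Borel; see [Bes]).
3. $K_0(\mathfrak{so}(3))=K_0(\mathfrak{spin}(9))=0$, and $K_0(\mathfrak{sp}(m)\oplus\mathfrak{sp}(1))=K(\mathfrak{sp}(m))$ for $m\ge2$ (see [Ale, Sa]).

Let $\mathfrak h\subset\mathfrak{so}(V)$ be a completely reducible conformal holonomy algebra. Then $\mathfrak h_{\mathbb C}$ is completely reducible, and $\mathfrak h_{\mathbb C}=L(\mathfrak h_{\mathbb C})$ by Theorem A.

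**Step 1: $\mathfrak h_{\mathbb C}$ is semisimple.** Let $Z\in\mathfrak{so}(V_{\mathbb C})$ commute with $\mathfrak h_{\mathbb C}$, and let $R\in K_0(\mathfrak h_{\mathbb C})$. The Bianchi identity gives
$$ZR(u,w)y=R(y,w)Zu-R(y,u)Zw.$$
Taking the trace in $y$ gives $\operatorname{tr}(ZR(u,w))=0$. Hence $Z$ is trace-orthogonal to $\mathfrak h_{\mathbb C}$.

By complete reducibility, $\mathfrak h_{\mathbb C}$ is reductive and each central element $A$ is diagonalisable. Let $Z$ have the same eigenspaces as $A$, with the complex conjugate eigenvalues. Then $Z$ is skew and commutes with $\mathfrak h_{\mathbb C}$. So $\operatorname{tr}(ZA)=0$, which forces $A=0$.

**Step 2: splitting.** Let $\mathfrak k$ be a compact real form of $\mathfrak h_{\mathbb C}$. It generates a compact subgroup of $O(V_{\mathbb C})$, so it preserves a Euclidean real form $V'$ of $V_{\mathbb C}$. Since $L$ commutes with complexification, $\mathfrak k=L(\mathfrak k)$. Decompose $V'$ orthogonally into a trivial summand $V'_0$ and nontrivial irreducible summands $V_i'$.

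Let $R\in K_0(\mathfrak k)$ and $i\neq j$. Pair symmetry gives $R(V_i',V_j')=0$. The Bianchi identity then gives $R(V_i',V_i')V_j'=0$. Therefore
$$R=\sum_i R_i,\qquad R_i\in K_0(\mathfrak k_i),\qquad \mathfrak k_i=\mathfrak k\cap\mathfrak{so}(V_i').\tag{6}$$
It follows that $\mathfrak k=\bigoplus\mathfrak k_i$, and that $\mathfrak k_i=L(\mathfrak k_i)$ acts irreducibly on $V_i'$.

By facts 1–3, the complexification of $(\mathfrak k_i,V_i')$ is in the left column of the table of blocks, unless $\dim V_i'=4$ and $\mathfrak k_i$ is $\mathfrak{so}(4)$ or $\mathfrak{su}(2)$.

**Step 3: there is no four-dimensional factor.** Such a factor would define a parallel nondegenerate subbundle $\mathcal V\subset\mathcal T\otimes\mathbb C$ of rank $4<n+2$. Apply Lemma 1 to the orthogonal projection onto $\mathcal V$. It shows that the component $X_i$ of $X$ in $\mathcal V$ is non-null on a dense open set.

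At a point of that set, let $R\in K_0((\mathfrak h_x)_X)$. Its component $R_i$ in the complexification of (6) annihilates $X_i$. So $R_i$ is a Ricci-flat curvature tensor on a nondegenerate three-dimensional space, and $R_i=0$.

By Proposition 2, $\Omega$ acts trivially on $\mathcal V$ over a dense set, hence everywhere. Then $\mathfrak h$ acts trivially on $\mathcal V$, a contradiction.

**Step 4: real forms.** The remaining factors of $\mathfrak h_{\mathbb C}$ are simple. Conjugation with respect to $V$ therefore permutes them, together with the summands on which they act. Two interchanged factors give a complex block. A fixed factor gives a real form of an entry in the left column, and these real forms are as follows.

- For $\mathfrak{so}(m,\mathbb C)$ we get $\mathfrak{so}(r,s)$.
- For $\mathfrak{sl}(m,\mathbb C)$, conjugation preserves or interchanges the inequivalent modules $\mathbb C^m$ and $\mathbb C^{m*}$. This gives $\mathfrak{sl}(m,\mathbb R)$ or $\mathfrak{su}(r,s)$.
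- For $\mathfrak{sp}(2m,\mathbb C)$, the commutant $M_2(\mathbb C)$ has real form $M_2(\mathbb R)$ or $\mathbb H$. This gives $\mathfrak{sp}(2m,\mathbb R)$ or $\mathfrak{sp}(r,s)$.
- The algebra $\mathfrak g_2^{\mathbb C}$ has just two real forms. The spin representation of $\mathfrak{so}(7,\mathbb C)$ is real only for $\mathfrak{so}(7)$ and $\mathfrak{so}(3,4)$.

These are the real blocks. ∎

## 4. Ricci-flat cones

In this section a *cone* is a real-analytic Ricci-flat pseudo-Riemannian manifold $\mathcal C$ with a vector field $X$ such that $\nabla X=\mathrm{Id}$. Its curvature $R$ annihilates $X$. Fix $o\in\mathcal C$ with $v=X(o)\ne0$, and put $V=T_o\mathcal C$.

If $v$ is non-null with sign $\varepsilon$, the metric near $o$ has the form $\varepsilon\,dr^2+r^2\gamma$, with $X=r\partial_r$.

If $v$ is null, then $\{\langle X,X\rangle=0\}$ is a hypersurface near $o$ with tangent spaces $X^\perp$. Let $M$ be a *slice*, meaning a hypersurface in it transverse to $X$. The induced metric on $M$ is nondegenerate, and $T\mathcal C|_M$ is its normal tractor bundle [CG1]. Indeed, the Gauss and Weingarten formulas have the form (1) for some symmetric tensor $P$. Ricci-flatness says that the $TM$-block of the curvature is trace-free, which forces $P$ to be the Schouten tensor.

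**Lemma 3.** *Suppose the holonomy algebra of $\mathcal C$ lies in a simple algebra $\mathfrak g\subset\mathfrak{so}(V)$ with $\mathfrak g_v\ne0$.*

*(a) If $R_o(\Lambda^2V)=\mathfrak g_v$, then $\mathcal C$ has holonomy algebra $\mathfrak g$.*

*(b) If $v$ is null and $R_o(\Lambda^2v^\perp)$ generates the Lie algebra $\mathfrak g_v$, then a slice through $o$ has conformal holonomy algebra $\mathfrak g$.*

*Proof.* Work on $\mathcal C$ in (a) and on the slice in (b), and trivialise by radial parallel transport. The curvature at $x$ generates a subalgebra $\mathfrak a_x\subset\mathfrak g_{X(x)}$. For $x$ near $o$, semicontinuity gives
$$\dim\mathfrak a_x\ge\dim\mathfrak a_o=\dim\mathfrak g_v\ge\dim\mathfrak g_{X(x)}.$$
So the holonomy algebra contains $\mathfrak g_{X(x)}$.

In (a) the vectors $X(x)$ fill a neighbourhood of $v$, because $\nabla X=\mathrm{Id}$. In (b) the lines $\mathbb RX(x)$ fill a neighbourhood of $\mathbb Rv$ in the quadric, by Lemma 1. In both cases the holonomy algebra contains $\operatorname{Ad}(k)\mathfrak g_v$ for all $k$ near the identity in the connected group of $\mathfrak g$. These spaces span a nonzero ideal, which must be $\mathfrak g$. ∎

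**Proposition 4.** *Let $(\mathfrak g,V)$ be a real block.*

*(i) For each sign $\varepsilon$ taken by the quadratic form of $V$, some cone $\varepsilon\,dr^2+r^2\gamma$ has holonomy $(\mathfrak g,V)$.*

*(ii) If $V$ is indefinite and $\mathfrak g$ is a real form of $\mathfrak{sl}(m,\mathbb C)$ or $\mathfrak{sp}(2m,\mathbb C)$, then $\mathfrak g$ is the conformal holonomy algebra of a slice in a cone.*

We prove this family by family. The constructions in 4.1 and 4.2 follow [Ar2] and [Br1].

### 4.1 Orthogonal blocks

Let $d=m-1\ge4$. Let $\gamma$ be a product of two space forms of dimensions $d_1=2$ and $d_2=d-2$, with $\operatorname{Ric}^\gamma=\varepsilon(d-1)\gamma$. Any signature is possible.

At $r=1$ the curvature operator of the cone has the eigenvalues $\varepsilon\frac{d-1}{d_i-1}-\varepsilon$ and $-\varepsilon$ on $\Lambda^2v^\perp=\mathfrak g_v$. All are nonzero, so Lemma 3(a) applies.

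### 4.2 Exceptional blocks

Bryant [Br1] showed that the cones over $SU(3)/T^2$ and $SO(5)/SO(3)$ have holonomy $G_2$ and $\mathrm{Spin}(7)$. Here $SO(3)$ acts irreducibly on $\mathbb R^5$, and the metrics come from suitable negative multiples of the Killing forms.

The complexifications of these spaces have the further real forms
$$SU(2,1)/T^2,\qquad SL(3,\mathbb R)/\{\text{diagonal matrices}\},\qquad SO(3,2)/SO(2,1).$$
Their signatures are $(2,4)$, $(3,3)$ and $(3,4)$, with positive directions counted first.

The holonomy algebra of an analytic metric is spanned by the curvature and its covariant derivatives at one point, so it commutes with complexification. The three cones $dr^2+r^2\gamma$ therefore have holonomy $\mathfrak g_{2(2)}\subset\mathfrak{so}(3,4)$, $\mathfrak g_{2(2)}\subset\mathfrak{so}(4,3)$ and $\mathfrak{spin}(3,4)\subset\mathfrak{so}(4,4)$.

Negating these five cone metrics gives the cases $\varepsilon=-1$. For $\mathfrak{spin}(3,4)$ the two signs of the metric give isomorphic blocks. Indeed, the Clifford product of a spacelike and a timelike unit vector is an anti-isometry of $\mathbb R^{4,4}$ that normalises $\mathfrak{spin}(3,4)$.

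### 4.3 The blocks $\mathfrak{su}(r,s)$ and $\mathfrak{sl}(m,\mathbb R)$

Let $\mathbb A=\mathbb R[j]$, with $j^2=-1$ or $j^2=1$ respectively. Then $V=\mathbb A^m$ has a Hermitian form $H$ whose special unitary algebra is $\mathfrak g$. The usual formulas of Kähler geometry hold over $\mathbb A$.

Choose $v$ with $\dim_{\mathbb R}\mathbb Av=2$. Every non-null vector has this property, and so does some null vector if $V$ is indefinite.

*Choice of curvature.* Write $v=w+\omega\in\mathbb C^m\oplus\mathbb C^{m*}$, with $w,\omega\neq0$. Then $\mathfrak g_v\otimes\mathbb C$ is the trace-free part of $\ker\omega\otimes\operatorname{ann}w$.

Choose bases $a_i$ and $b_i$ of these two spaces with $b_l(a_i)=\lambda_i\delta_{il}$ and $\lambda_i\in\{0,1\}$. The trace-free part is spanned by the trace-free elements $a_i\otimes b_l$, together with $(a_i+a_l)\otimes(b_i-b_l)$ for $i\ne l$ and $\lambda_i=\lambda_l=1$. All of these are null bivectors.

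So $\mathfrak g_v\otimes\mathbb C$ has a basis $\beta_1,\dots,\beta_N$ of null bivectors. The tensor $R=\sum\beta_k\otimes\beta_k$ lies in $K_0(\mathfrak g_v\otimes\mathbb C)$ and has image $\mathfrak g_v\otimes\mathbb C$.

If $v$ is null, take $\beta_1=w\otimes\omega=v\wedge\omega$. The annihilator of $\Lambda^2v^\perp$ is $v\wedge V_{\mathbb C}$. It meets $\mathfrak g_v\otimes\mathbb C$ exactly in $\mathbb C\beta_1$, because a nonzero element of the intersection has as its image a $j$-invariant plane containing $v$. Hence
$$R(\Lambda^2v^\perp)=\operatorname{span}(\beta_2,\dots,\beta_N).$$
The element $\beta_1$ is central in $\mathfrak g_v\otimes\mathbb C$. Since $m\ge3$, there are $a\in\ker\omega$ and $b\in\operatorname{ann}w$ with $b(a)=1$, and then $\beta_1=[w\otimes b,a\otimes\omega]$. Thus $\beta_2,\dots,\beta_N$ generate $\mathfrak g_v\otimes\mathbb C$.

The curvature conditions in Lemma 3 are Zariski open. So some real $R_0\in K_0(\mathfrak g_v)$ satisfies (a), and also (b) when $v$ is null.

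*Construction of the cone.* Choose $\mathbb A$-linear coordinates $z=(z_0,z')$ with $v=(1,0)$. There is a real polynomial $Q$ of bidegree $(2,2)$ in $z-v$ such that the Kähler potential $H+Q$ has curvature $R_0$ at $v$. It depends only on $z'$, because $R_0$ annihilates $\mathbb Av$. It is harmonic, because $R_0$ is Ricci-flat.

We seek a potential $F=z_0\bar z_0\,u(z'/z_0)$ satisfying
$$\det(F_{k\bar l})=\det(H_{k\bar l}).\tag{7}$$
By homogeneity this is a single analytic second-order equation for $u$. The function $u_1=H(1,z')+Q(z')$ gives $F_1=H+Q+O(|z-v|^5)$. Since $Q$ is harmonic, $u_1$ solves (7) up to $O(|z'|^3)$.

At $z'=0$ the symbol of the linearised equation is a nonzero multiple of $\langle\xi,\xi\rangle$, where $\xi$ ranges over the annihilator of $\mathbb Av$. That space has real dimension $2m-2>m$, so it contains a non-null $\xi$.

Apply the Cauchy–Kovalevskaya theorem on the hyperplane $\xi(z')=0$, with the Cauchy data of $u_1$. The Taylor coefficients of the solution through order four are determined by the data and by at most two derivatives of the equation. Hence $u=u_1+O(|z'|^5)$.

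The metric with potential $F$ has curvature $R_0$ at $v$. By (7) the form $dz_0\wedge\dots\wedge dz_{m-1}$ is parallel, so the metric is Ricci-flat with holonomy in $\mathfrak g$. The Euler field $X$ is a homothety of weight two, with dual one-form $\frac12dF$. Hence $\nabla X=\mathrm{Id}$, and Lemma 3 applies.

### 4.4 The blocks $\mathfrak{sp}(r,s)$ and $\mathfrak{sp}(2m,\mathbb R)$

Let $\mathbb B$ be the quaternions or the split quaternions respectively, so that $V=\mathbb B^m$. The imaginary units act by skew endomorphisms $I_1,I_2,I_3$ with $I_k^2=-\varepsilon_k$, where $\varepsilon_k=\pm1$. The algebra $\mathfrak g$ is their commutant in $\mathfrak{so}(V)$.

Choose $v$ with $\dim_{\mathbb R}\mathbb Bv=4$. Again every non-null vector has this property, and so does some null vector if $V$ is indefinite.

Write $V_{\mathbb C}=S\otimes\mathbb C^2$, with metric $\sigma\otimes\eta$ for symplectic forms $\sigma$ and $\eta$. Fix $h_1,h_2\in\mathbb C^2$ with $\eta(h_1,h_2)=1$. Then $\mathfrak g_{\mathbb C}=S^2S^*$ and $K(\mathfrak g_{\mathbb C})=K_0(\mathfrak g_{\mathbb C})\cong S^4S^*$ (see [Sa]). A curvature tensor $R$ corresponds to the quartic
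$$\rho(e)=\langle R(u,w)w,u\rangle,\qquad u=e\otimes h_1,\quad w=e\otimes h_2.$$
The image of $R$ is the span of the second derivatives of $\rho$.

If $v=v_1\otimes h_1+v_2\otimes h_2$, then $\mathfrak g_v\otimes\mathbb C=S^2S'$, where $S'=\operatorname{ann}(v_1,v_2)$ has dimension $2m-2\ge2$. Choose a real $a\in\mathfrak g_v$ that is nondegenerate as an element of $S^2S'$.

Choose a $\mathbb B$-linear map $b:V\to\mathbb B$ with $b(v)=1$. On the flat space $V\oplus\mathbb B$ define the skew $\mathbb B$-linear map
$$A(u,t)=(au-b^*t,\ bu).$$
At $y_0=(v,0)$ we have $Ay_0=(0,1)$, a unit vector. The moment maps $\mu_k(y)=\langle I_kAy,y\rangle$ vanish at $y_0$.

The local quotient of $\mu^{-1}(0)$ by the flow of $A$ is hyperkähler or hypersymplectic [HKLR, Hi]. Its tangent space at $[y_0]$ is $V$, and its holonomy lies in $\mathfrak g$. The Euler field is tangent to $\mu^{-1}(0)$, horizontal and invariant. It descends to a field $X$ with $\nabla X=\mathrm{Id}$ and $X([y_0])=v$.

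The normals $I_kAy_0$ to $\mu^{-1}(0)$ are mutually orthogonal, with squared lengths $\varepsilon_k$. The formulas of Gauss and O'Neill give
$$\langle R(u,w)w,u\rangle=3\langle au,w\rangle^2+\sum_k\varepsilon_k\big(\langle I_kau,u\rangle\langle I_kaw,w\rangle-\langle I_kau,w\rangle^2\big).$$
Put $u=e\otimes h_1$ and $w=e\otimes h_2$. The $k$-th bracket becomes $\sigma(ae,e)^2\det(I_k|_{\mathbb C^2})=\varepsilon_k\sigma(ae,e)^2$. Hence $\rho(e)=6\,\sigma(ae,e)^2$.

In matrix notation, the second derivatives of $\rho$ span the image of the map
$$S^2(S')^*\to S^2S',\qquad\theta\mapsto2a\theta a+\operatorname{tr}(a\theta)\,a.$$
If $\theta$ is in the kernel, then $2a\theta=-\operatorname{tr}(a\theta)\,\mathrm{Id}$. Taking traces gives $\operatorname{tr}(a\theta)=0$, so $\theta=0$. The map is therefore bijective, and $R(\Lambda^2V)=\mathfrak g_v$.

Finally, $\mathfrak g\cap(v\wedge V)=0$, since a nonzero element would have a two-dimensional image containing $\mathbb Bv$. So $\Lambda^2v^\perp$ surjects onto $\mathfrak g_v^*$, and $R(\Lambda^2v^\perp)=\mathfrak g_v$ as well. Lemma 3 applies, and Proposition 4 is proved. ∎

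## 5. Sufficiency in Theorem C

### 5.1 All cases except a single real block

Suppose that $(\mathfrak h,V)$ is not itself a real block. We assign a cone to each summand.

- For a real block, take a cone $\varepsilon_i\,dr_i^2+r_i^2\gamma_i$ on $\mathbb R_{>0}\times N_i$ from Proposition 4(i).
- For a complex block, complexify the cone of its compact real form and take the real part. This gives $\operatorname{Re}(dz_i^2+z_i^2\gamma_i)$ on $\mathbb C^*\times N_i$, whose holonomy is the complex block.
- Split $V_0$ into orthogonal non-null lines, and regard each as a cone over a point.

The product of these cones is a cone $\mathcal C=\mathcal R\times\prod N_i$, where $\mathcal R$ is the space of radial coordinates. On it
$$\langle X,X\rangle=\sum\varepsilon_ir_i^2+\sum\operatorname{Re}z_i^2 .$$
This function has a zero if a complex block is present. Otherwise there are at least two real summands. Since $V$ is indefinite, we can then choose the signs $\varepsilon_i$ not all equal, and again there is a zero.

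Take a slice $M=\Sigma\times\prod N_i$, where $\Sigma$ is a small slice in the null cone of $\mathcal R$. Use the frames $(\partial_r,r^{-1}E_a)$ and their holomorphic analogues. In these frames the connection form of $\mathcal C$ is pulled back from $\prod N_i$. Its restriction to $M$ therefore has the same holonomy algebra as $\mathcal C$, namely $\bigoplus\mathfrak h_i$.

### 5.2 A single real block

Here $V$ is indefinite. By Proposition 4(ii), only $\mathfrak g=\mathfrak{so}(p+1,q+1)$, $\mathfrak g_{2(2)}$ and $\mathfrak{spin}(3,4)$ remain. By a *structure* we mean, respectively, a conformal structure, an oriented generic 2-distribution in dimension 5, or an oriented generic 3-distribution in dimension 6.

By [HS, §3], such a distribution induces a conformal structure whose normal Cartan connection extends the normal $\mathfrak g$-valued Cartan connection of the distribution. So the conformal holonomy lies in $\mathfrak g$, and it is zero only if the distribution is flat. The construction is local and depends on a finite jet. Replacing $c$ by $-c$ gives both signatures for $\mathfrak g_{2(2)}$.

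The connected group $G$ with Lie algebra $\mathfrak g$ acts by automorphisms on the flat model, whose tractor bundle is trivial with fibre $V$. The big cell of the model is a graded nilpotent group diffeomorphic to $\mathbb R^n$. Its left translations belong to $G$.

*A compactly supported deformation.* Take any non-flat germ of a structure. In suitable coordinates, its dilates converge smoothly on compact sets to the flat structure on $\mathbb R^n$. For distributions this is the nilpotent approximation [Bel].

Interpolate between a sufficiently close dilate and the flat structure, by applying a cut-off function to the metric or to spanning vector fields. Nondegeneracy and genericity are open conditions. We obtain a non-flat structure that is standard outside a compact subset of the interior of a closed ball $\mathcal B$. Its holonomy algebra, based on $\partial\mathcal B$ and read in the flat trivialisation, is a nonzero subalgebra $\mathfrak a\subset\mathfrak g$.

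*Patching.* Let $N=\dim\mathfrak g$. Since $\mathfrak g$ is simple, some $(k_1,\dots,k_N)\in G^N$ satisfies $\sum\operatorname{Ad}(k_i)\mathfrak a=\mathfrak g$. By analyticity such tuples are dense. The tuples for which the balls $k_i\mathcal B$ are disjoint subsets of $\mathbb R^n$ form a nonempty open set, as translations show. Choose a tuple with both properties.

Transplant the deformed structure to each ball $k_i\mathcal B$, and keep the flat structure on the connected complement. The resulting holonomy algebra contains every $\operatorname{Ad}(k_i)\mathfrak a$, so it equals $\mathfrak g$.

*Analytic examples.* Finitely many curvature values, transported along finitely many paths, already span $\mathfrak g$. Approximate the metric or the spanning vector fields by polynomials, in a sufficiently high $C^k$ norm, on a ball containing these paths. The new structure is analytic. Its holonomy algebra has dimension at least $N$ and lies in a conjugate of $\mathfrak g$, so it equals that conjugate.

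This proves Theorem C. An irreducible algebra is a single irreducible block with indefinite metric, so Theorem B follows. ∎

## 6. Complex holonomy and consequences

**Proof of Theorem D.** By Lemma 1, $\langle JX,X\rangle\neq0$ on a dense open set. Work locally there. Replacing $J$ by $-J$ if necessary, choose $g\in c$ with $\langle JX,X\rangle=1$.

The tractor $JX$ is null. Differentiating $\langle JX,X\rangle=1$ shows that it is orthogonal to $TM$. Hence $JX=Y$. So $J$ preserves $TM=\{X,Y\}^\perp$, and it restricts to a $D$-parallel, $g$-symmetric complex structure $j$. By (1),
$$P(u)=\nabla_u(JX)=ju.$$
The form $\gamma=g(j\cdot,\cdot)+ig$ is complex bilinear and parallel. It is therefore a holomorphic metric with Levi-Civita connection $D$, and $g=\operatorname{Im}\gamma$.

For any holomorphic metric $\gamma$, the metric $g=\operatorname{Im}\gamma$ satisfies $\operatorname{Ric}^g=2\operatorname{Re}\operatorname{Ric}^\gamma$. Also $\operatorname{Ric}^g=(n-2)P+(\operatorname{tr}P)g$ and $\operatorname{tr}j=0$. Thus $P=j$ is equivalent to $\operatorname{Ric}^\gamma=(d-1)\gamma$.

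When this holds, make $\mathcal T$ a complex bundle by setting $iX=Y$ and $iu=ju$. Then (1) is the complex linear connection
$$\nabla_uX=u,\qquad\nabla_uw=D_uw-\gamma(u,w)X.$$
This is the Levi-Civita connection of $dz^2+z^2\gamma$ along $z=1$. As in 5.1, it has the same holonomy as the cone. ∎

**A compact example.** The cone over the left-invariant nearly Kähler metric on $SU(2)\times SU(2)$ has holonomy $G_2$ [Bä]. Complexify this metric to a left-invariant holomorphic metric $\gamma$ on $SL(2,\mathbb C)^2$, and divide on the left by a cocompact lattice. Then $\operatorname{Im}\gamma$ gives a closed manifold of signature $(6,6)$ with conformal holonomy algebra $\mathfrak g_2^{\mathbb C}$.

**Corollary 5.** *Suppose $\mathfrak{hol}(M,c)\ne\mathfrak{so}(p+1,q+1)$ acts irreducibly on $\mathbb C^{n+2}$. Then, up to sign, $c$ is locally induced by a generic 2-distribution in dimension 5 or a generic 3-distribution in dimension 6.*

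*Proof.* The only such algebras in Theorem B are $\mathfrak g_{2(2)}$ and $\mathfrak{spin}(3,4)$. Apply the holonomy characterisation in [HS]. ∎

**Corollary 6.** *Let $M$ be simply connected and spin, with irreducible conformal holonomy. In the order of the rows of Theorem B, the space of complex twistor spinors has dimension*
$$0,\quad2,\quad r+s+1,\quad1,\quad1,\quad0,\quad2,\quad1.$$

*Proof.* Twistor spinors correspond to parallel spin tractors (see [HS, §2]), hence to holonomy-invariant spinors of $\mathbb R^{p+1,q+1}$. Baum and Kath [BK] computed the dimensions of the spaces of invariant spinors for these algebras. ∎

Alt, Di Scala and Leistner [ADL] asked whether the isotropy representation of an irreducible symmetric space can be a proper conformal holonomy, and surmised that it cannot. There is exactly one exceptional family.

**Corollary 7.** *The irreducible isotropy representations of non-flat pseudo-Riemannian symmetric spaces that occur as conformal holonomy are $\mathfrak{so}(p+1,q+1)$ and $\mathfrak{so}(m,\mathbb C)$ with $m\ge5$.*

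*Proof.* These two families are the isotropy algebras of the real and complex spheres. For the other entries of Theorem B, every curvature tensor is Ricci-flat, as one sees by complexifying the compact case [Sa]. A non-flat irreducible symmetric space is never Ricci-flat (see [ADL]). ∎
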